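\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\E}{\mathbf E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The edge of the resonance spectrum on random covers]{The edge of the Pollicott--Ruelle spectrum on random covers of an Anosov surface}
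\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed orientable surface with Anosov geodesic flow, and let $M_n\to M$ be a uniformly random cover of degree $n$. We locate the edge of the set of new Pollicott--Ruelle resonances of $M_n$ up to a polynomially small error. Write $\delta_0=\frac12\Pr(-2\psi^u)$, where $\psi^u$ is the unstable Jacobian. For some $b>0$, with probability $1-\cO(n^{-b})$ and up to height $n^b$, no new resonance lies more than $n^{-b}$ to the right of the line $\re z=\delta_0$, and every point of this line is within $n^{-b}$ of a new resonance. A gap without rate, in fixed compact sets, was obtained by J.~Moy, who left open both a polynomial rate and the optimality of $\delta_0$.

The same statement holds for the new zeros of the Ruelle zeta function, with critical line $\re z=h_{\rm top}/2$. Both results come from a comparison between dynamical determinants and a Dirichlet series with Poisson coefficients, valid at polynomially small distances from the critical line.
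\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Reminders on Pollicott--Ruelle resonances}
The decay of correlations of a chaotic flow is governed by a discrete set of complex frequencies, its \emph{resonances}. For the geodesic flow of a closed hyperbolic surface, those of real part $>-1$ are the numbers $-\frac12\pm\ii\sqrt{\lambda_j-1/4}$, where $\lambda_j$ runs over the Laplace spectrum \cite{DFG15}. All but finitely many lie on a vertical line. In variable curvature this description is lost, and the natural operator is no longer self-adjoint. We are concerned with what remains of the critical line when the surface is a large random cover.

\subsubsection{The dynamical determinant}
Throughout, $M$ is a smooth, closed, connected, orientable Riemannian surface whose geodesic flow $\varphi_t=\ee^{tX}$ on $\cM=SM$ is Anosov. Negatively curved surfaces are the main example. Let $\cG$ be the set of oriented closed geodesics. For $\gamma\in\cG$ we denote by $\ell(\gamma)$ the length, by $\ell^\sharp(\gamma)$ the primitive length and by $P_\gamma$ the linearized Poincar\'e map.

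The resolvent $(X+z)^{-1}:C^\infty(\cM)\to\mathcal D'(\cM)$ continues meromorphically from $\re z>0$ to $\mathbf C$ \cite{BL07,FS11}, and its poles are the Pollicott--Ruelle resonances. By \cite{GLP13,DZ16} they are, with multiplicities, the zeros of the entire function given for $\re z>0$ by
\[d_M(z)=\exp\Big(-\sum_{\gamma\in\cG}\frac{\ell^\sharp(\gamma)\,\ee^{-z\ell(\gamma)}}{\ell(\gamma)\,|\det(I-P_\gamma)|}\Big).\]

\subsubsection{The Ruelle zeta function}
The unweighted distribution of lengths is encoded by
\[\zeta_M(z)=\prod_{\gamma\ \mathrm{primitive}}\big(1-\ee^{-z\ell(\gamma)}\big),\qquad \re z>h_{\rm top},\]
where $h_{\rm top}$ is the topological entropy. This function also continues meromorphically \cite{GLP13,DZ16}. The analogue of the Riemann hypothesis would be the absence of nontrivial zeros to the right of $\re z=h_{\rm top}/2$.

\subsection{Random covers and spectral gaps}

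\subsubsection{The setting}
Let $\Gamma=\pi_1(M)$. Pick $\pi_n$ uniformly in $\mathrm{Hom}(\Gamma,\mathfrak S_n)$ and let $M_n\to M$ be the associated cover of degree $n$. The resonances of $M$ are resonances of $M_n$. The remaining ones, that is the zeros of $d_{M_n}/d_M$, are called \emph{new}. We write $\Pr$ for the topological pressure and $\psi^u=\frac{\dd}{\dd t}\big|_{t=0}\log|\det\dd\varphi_t|_{E^u}|$, and we set
\[\delta_0:=\tfrac12\Pr(-2\psi^u).\]
In curvature $-1$ one has $\delta_0=-\frac12$.

\subsubsection{Earlier work}
Three lines of results are closest to ours.
\begin{itemize}
\item \emph{Gaps for the Laplacian.} Magee, Puder and van Handel \cite{MPvH25} proved strong convergence of the representations attached to $\pi_n$. It implies that random covers of a hyperbolic surface have no new eigenvalue below $\frac14-o(1)$, improving on \cite{MNP22}. Hide, Moy and Naud \cite{HMN25} treated variable curvature. In constant curvature, Hide, Macera and Thomas \cite{HMT25} obtained the rate $\frac14-\cO(n^{-b})$, and Kim and Tao \cite{KT26} located the eigenvalues above $\frac14$ with polynomial precision.

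\item \emph{Gaps for resonances.} Moy \cite{Moy26} proved that for any fixed compact subset of $\{\re z>\delta_0\}$, with probability tending to one, $M_n$ has no new resonance in this set. He expects $\delta_0$ to be optimal. He also suggests that his method could let the compact set approach the line at distance $c/\log n$, and notes that a polynomial rate would need new ideas.

\item \emph{Fluctuations.} The numbers of short closed geodesics of $M_n$ are asymptotically independent Poisson variables \cite{MP23,PZ22,Mao23a}. Through trace formulas, this led to random matrix statistics for the Laplacian in the works of Naud \cite{Nau22}, Maoz \cite{Mao23b} and Moy \cite{Moy24}, where the limit $n\to\infty$ is taken at a fixed spectral scale.
\end{itemize}

\subsection{Main results}

\subsubsection{The edge of the new resonances}
Our first theorem gives a polynomial rate for the gap. It also shows that the gap is optimal, for every Anosov surface and at every point of the line.

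\begin{thm}\label{thm:res}
There are constants $b,C>0$, depending only on $M$, such that with probability at least $1-Cn^{-b}$ the following hold.
\begin{enumerate}[\normalfont(i)]
\item \textbf{Resonance-free region.} The cover $M_n$ has no new resonance with $\re z\ge\delta_0+n^{-b}$ and $|\im z|\le n^b$.
\item \textbf{Accumulation on the critical line.} Every point of the segment $\delta_0+\ii[-n^b,n^b]$ is within distance $n^{-b}$ of a new resonance of $M_n$.
\end{enumerate}
\end{thm}

In constant curvature, statements of this kind follow from \cite{HMT25,KT26}, because the problem is then self-adjoint. Let us comment on the general case.
\begin{itemize}
\item Item (ii) does not follow from a description of the spectrum of the universal cover. For non-normal operators, such information only yields approximate eigenvalues, which may be far from the true ones.
\item We make no attempt to compute $b$. The theorem says nothing above height $n^b$, so it does not decide the high frequency conjectures of \cite{Moy26}.
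\end{itemize}

\subsubsection{A Riemann hypothesis for the Ruelle zeta function}
The same proof locates the new zeros of $\zeta_{M_n}$.

\begin{thm}\label{thm:zeta}
The quotient $\zeta_{M_n}/\zeta_M$ is holomorphic in $\{\re z>0\}$. There are $b,C>0$ such that, with probability at least $1-Cn^{-b}$, it has no zero with $\re z\ge\frac12h_{\rm top}+n^{-b}$ and $|\im z|\le n^b$, and it has a zero within distance $n^{-b}$ of every point of $\frac12h_{\rm top}+\ii[-n^b,n^b]$.
\end{thm}

\subsubsection{The Poisson model near the critical line}\label{sss:model}
We treat the two theorems together, by considering the two choices
\begin{align*}
\text{(R)}\qquad & w(\gamma)=\frac{\ell^\sharp(\gamma)}{|\det(I-P_\gamma)|}, & \delta&=\delta_0,\\
\text{(Z)}\qquad & w(\gamma)=\frac{\ell^\sharp(\gamma)\tr P_\gamma}{|\det(I-P_\gamma)|}, & \delta&=\tfrac12h_{\rm top}.
\end{align*}
Let $F_n(\alpha)$ be the number of fixed points of $\pi_n(\alpha)$. It only depends on the conjugacy class of $\alpha$, so $F_n(\gamma)$ makes sense for $\gamma\in\cG$. For $\re z$ large, put
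\begin{equation}\label{eq:dn}
\begin{gathered}
d_n(z)=\exp\Big(-\sum_{\gamma\in\cG}(F_n(\gamma)-1)\frac{w(\gamma)}{\ell(\gamma)}\ee^{-z\ell(\gamma)}\Big),\\
\Phi_n(z)=\frac{d_n'(z)}{d_n(z)}=\sum_{\gamma\in\cG}(F_n(\gamma)-1)w(\gamma)\ee^{-z\ell(\gamma)}.
\end{gathered}
\end{equation}
In case (R) we have $d_n=d_{M_n}/d_M$. In both cases $d_n$ extends holomorphically to $\re z>\delta_-:=\min(\delta,0)-1$, see Proposition \ref{prop:factor}.

Let $\cG_0$ be the set of primitive unoriented closed geodesics. Take independent Poisson variables $Z_{\gamma,d}$ of mean $1/d$, for $\gamma\in\cG_0$ and $d\ge1$, and set $F_\infty(\gamma^{\pm j})=\sum_{d|j}dZ_{\gamma,d}$. We define $\Phi_\infty$ by replacing $F_n$ with $F_\infty$ in the last series. It is holomorphic in $\re z>\delta$, with values in every $L^m$ (Lemma \ref{lem:poisson}). Finally, let
\[\cD(R,\eps)=\{z:\ \re z\ge\delta+\eps,\ |\im z|\le R\}.\]

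\begin{thm}\label{thm:model}
In both cases, for $R\ge2$, $0<\eps\le\frac12$ and $n\ge2$, there is an event $\cE_n=\cE_n(R,\eps)$ with the following properties.
\begin{enumerate}[\normalfont(i)]
\item The complement of $\cE_n$ has probability at most $C(R/\eps)^Cn^{-1}$. On $\cE_n$ we have $\log|d_n|\ge-Cn(R/\eps)^C$ throughout $\cD(R,\eps)$.
\item For all $m\ge1$ and $z_1,\dots,z_m\in\cD(R,\eps)$,
\[\Big|\E\Big[\mathbf 1_{\cE_n}\prod_{j=1}^m\Phi_n(z_j)\Big]-\E\Big[\prod_{j=1}^m\Phi_\infty(z_j)\Big]\Big|\le C_m(R/\eps)^{C_m}n^{-1/2}.\]
\end{enumerate}
Here $C$ depends only on $M$, and $C_m$ only on $M$ and $m$.
\end{thm}

Limits of this shape are known for characteristic polynomials of non-Hermitian random matrices outside their spectral disc \cite{BCG22}, with Poisson coefficients for sums of permutations \cite{CLZ24}. What matters here is that $\eps$ may be a negative power of $n$.

\subsection{Outline of the proof}

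\subsubsection{From resonances to singular values}
We average the transfer operator over a short time. This gives a finitely supported element $A(z)$ of the group algebra of $\Gamma$, whose coefficients are operators on an anisotropic Sobolev space. The zeros of $d_n$ are the points where $I-A(z)$ fails to be invertible in the representation defined by $\pi_n$. In the regular representation we bound the inverse by a power of $R/\eps$ on $\cD(R,\eps)$.

Following Girko's device \cite{Gir84}, we then work with the self-adjoint element $(I-A(z))^*(I-A(z))$. Its support does not depend on $\eps$. Long times, which are an obstacle when one estimates powers of $A(z)$ on $M_n$, only appear on the universal cover.

\subsubsection{The polynomial method}
Away from small singular values, $\Phi_n(z)$ is a smooth linear statistic of this self-adjoint element. The polynomial method of \cite{CGTV24,MPvH25} shows that its joint moments converge at a polynomial rate, without identifying the limit. We identify it afterwards by holomorphy: for $\re z$ large, the series \eqref{eq:dn} converges absolutely and Maoz's theorem applies termwise.

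\subsubsection{Why fluctuations force zeros}
At distance $\eps$ from the critical line, the $k$-th derivative of $\Phi_\infty$ has size $\eps^{-k-1}$. Indeed, only diagonal pairs of geodesics contribute to its variance, and the squared weights have pressure $2\delta$. On the other hand, if $d_n$ had no zero in a disc of radius $\eta$ centered on the line, then $\Phi_n^{(k)}$ would be $\cO(n^2\eta^{-k-1})$ near the center. For $\eps=n^{-8b}$, $\eta=n^{-4b}$ and $k$ a large constant, these two facts are incompatible. Second moments were used to produce resonances by Naud \cite{Nau09} and Jakobson--Naud \cite{JN10}, with an average over high frequencies in place of our average over covers.

\subsection{Notations}
\begin{enumerate}[---]
\item The letters $C,c$ denote positive constants that may change from line to line. They never depend on $n$, $R$, $\eps$ or $z$. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$.
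\item The word length of $\alpha\in\Gamma$ in the standard generators is $|\alpha|$. When a closed geodesic is used as an element of $\Gamma$, we take a shortest element of its conjugacy class.
\item The representation $\rho_n$ is the composition of $\pi_n$ with the standard representation of dimension $n-1$, so that $\Tr\rho_n(\alpha)=F_n(\alpha)-1$. The regular representation is $\rho_\infty$.
\item We put $\Omega_R=\{\re z>\delta_-,\ |\im z|<R\}$.
\end{enumerate}

\subsection{Organization of the paper}
\begin{itemize}
\item In \S\ref{sec:count} we collect the dynamical estimates in which the pressure appears.
\item In \S\ref{sec:det} we write $d_n$ as a finite determinant, uniformly in the cover, and we bound the inverse of $I-A(z)$ on the universal cover.
\item In \S\ref{sec:stat} we study linear statistics on random covers. The expansion of joint moments that this requires is proved in Appendix \ref{app}.
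\item Theorem \ref{thm:model} is proved in \S\ref{sec:model}, and Theorems \ref{thm:res} and \ref{thm:zeta} in \S\ref{sec:zeros}.
\end{itemize}

\section{Weighted counting of orbits}\label{sec:count}

We first recall some geometry \cite{Kli74,Ebe73}. The surface $M$ has genus $g\ge2$ and no conjugate points. Geodesics of the universal cover $\widetilde M$ are minimizing, $\widetilde M$ is Gromov hyperbolic, and two complete geodesics at bounded distance have the same image. Closed geodesics correspond bijectively to nontrivial conjugacy classes, and $|\gamma|\lesssim\ell(\gamma)$. The unstable bundle is orientable, so the eigenvalues of $P_\gamma$ are $\exp(\pm\int_\gamma\psi^u)$. In particular $w$ is positive and invariant under reversal of orientation. We write $\widetilde\cM=S\widetilde M$.

\subsection{The two cocycles}
In case (R), set $r=1$, $\mathcal J_t=1$ and $V=-\psi^u$. In case (Z), set $r=2$ and $V=0$, and let $\mathcal J_t(x)$ be the matrix, in the horizontal--vertical frame, of $\dd\varphi_t$ acting from the contact plane at $\varphi_{-t}x$ to the contact plane at $x$. In both cases $\mathcal J_t$ is a smooth $r\times r$ cocycle, $\delta=\frac12\Pr(2V)$, and
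\begin{equation}\label{eq:cocycle}
\|\mathcal J_t(\varphi_ty)\|\lesssim\exp\int_0^t(V+\psi^u)(\varphi_sy)\,\dd s\qquad(t\ge0).
\end{equation}
For $x$ on a closed orbit $\gamma$,
\begin{equation}\label{eq:weight}
w(\gamma)=\frac{\ell^\sharp(\gamma)\tr\mathcal J_{\ell(\gamma)}(x)}{|\det(I-P_\gamma)|}\asymp\ell^\sharp(\gamma)\,\ee^{\int_\gamma V}.
\end{equation}

\subsection{Closed geodesics}
For $\gamma\in\cG_0$ put $\omega(\gamma)=\exp\big(\int_\gamma V-\delta\ell(\gamma)\big)$.

\begin{lem}\label{lem:window}
There is $c_0>0$ such that $\omega(\gamma)\le\ee^{-c_0\ell(\gamma)}$. Moreover
\[\sum_{\gamma\in\cG_0,\ T<\ell(\gamma)\le T+1}\omega(\gamma)^2\lesssim\frac1{1+T}\qquad(T\ge0),\]
and the reverse inequality holds for $T$ large.
\end{lem}

\begin{proof}
Let $\mu$ maximize $\int2V\dd\mu$ among invariant probability measures. If the maximum were $2\delta$, then $\mu$ would be an equilibrium state of $2V$ with zero entropy. The equilibrium state of a H\"older potential has positive entropy, so the maximum is smaller than $2\delta$. This gives the first claim.

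The potential $U=2V-2\delta+1$ has pressure $1$ and the flow is mixing. The weighted prime orbit theorem \cite{Par88,PP90} then states that the sum of $\ee^{\int_\gamma U}$ over primitive orbits of length at most $T$ is asymptotic to $\ee^T/T$. Take the difference between $T+1$ and $T$.
\end{proof}

\subsection{Orbits on the universal cover}
The next lemma is how $\delta$ enters the upper bound. An analysis of this kind, for the spherical mean operator, underlies \cite{Moy26}. For a compact set $\mathcal K\subset\widetilde\cM$, $\alpha\in\Gamma$ and $t\ge0$, let
\[v_\alpha(t)=\int_{\mathcal K\cap\varphi_{-t}(\alpha\mathcal K)}\exp\Big(\int_0^t(V+\psi^u)(\varphi_sy)\,\dd s\Big)\dd y.\]

\begin{lem}\label{lem:l2}
We have $v_\alpha(t)=0$ if $|\alpha|>C(1+t)$, and $\sum_{\alpha}v_\alpha(t)^2\lesssim\ee^{2\delta t}$.
\end{lem}

\begin{proof}
The first claim holds because word length is comparable to distance. For the second, fix a small $r_0>0$ and let $B_t(x,r_0)$ denote Bowen balls. We use three standard facts \cite{BR75}. Integrals of a H\"older potential over $[0,t]$ vary by $\cO(1)$ on $B_t(x,r_0)$. The volume of this ball is $\lesssim\exp(-\int_0^t\psi^u(\varphi_sx)\dd s)$. The equilibrium state of $2V$ gives $B_t(x,r_0/2)$ a mass $\gtrsim\exp(\int_0^t2V(\varphi_sx)\dd s-2\delta t)$.

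Let $E\subset\cM$ be a maximal $(t,r_0)$-separated set. The balls of radius $r_0/2$ centered on $E$ are disjoint, so
\begin{equation}\label{eq:partition}
\sum_{x\in E}\exp\Big(2\int_0^tV(\varphi_sx)\,\dd s\Big)\lesssim\ee^{2\delta t}.
\end{equation}

We claim that there is $r_1>0$, independent of $t$, such that two orbits in $\widetilde\cM$ that are $r_1$-close at times $0$ and $t$ are $r_0$-close on all of $[0,t]$. Otherwise, there are geodesics $c_j,c_j'$ whose velocities are $o(1)$-close at times $0$ and $t_j$, but $r_0$-apart at a time $s_j$. By continuity, $s_j$ and $t_j-s_j$ tend to infinity. By hyperbolicity, $c_j$ and $c_j'$ stay at bounded distance on $[0,t_j]$. Recentering at time $s_j$ with the help of $\Gamma$, we obtain in the limit two complete geodesics at bounded distance. They differ by a time shift $\sigma\neq0$. Thus $c_j'(s_j)$ is $o(1)$-close to $c_j(s_j+\sigma)$ along a subsequence. Since geodesics minimize, $s_j=d(c_j'(0),c_j'(s_j))=s_j+\sigma+o(1)$, which is absurd.

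The balls $B_t(x,r_0)$ centered at the lifts of $E$ cover $\widetilde\cM$. Let $E_\alpha$ be the set of lifts whose ball meets $\mathcal K\cap\varphi_{-t}(\alpha\mathcal K)$. For $x\in E_\alpha$, the pair $(x,\alpha^{-1}\varphi_tx)$ lies in a fixed compact set. By the claim and the pigeonhole principle, $\#E_\alpha\le C$. Hence
\[v_\alpha(t)^2\lesssim\sum_{x\in E_\alpha}\exp\Big(2\int_0^tV(\varphi_sx)\,\dd s\Big).\]
Each point of $E$ occurs in a bounded number of these sums, and \eqref{eq:partition} concludes.
\end{proof}

\section{The dynamical determinant as a finite determinant}\label{sec:det}

This section is deterministic. All estimates are uniform with respect to the cover.

\subsection{The transfer operator in the group algebra}
Given a Hilbert space $\mathfrak h$, let $\mathcal A(\mathfrak h)$ be the Banach algebra of formal sums $T=\sum_{\alpha\in\Gamma}T_\alpha\alpha$, where $T_\alpha$ is a bounded operator on $\mathfrak h$ and
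\[\|T\|_*:=\sum_\alpha\ee^{|\alpha|}\|T_\alpha\|<\infty.\]
The product is convolution and the involution is $(T^*)_\alpha=(T_{\alpha^{-1}})^*$. We write $\|T\|_{\rm tr}$ for the same sum with trace norms. Operators on $\mathfrak h$ are viewed as elements supported at the identity. A unitary representation $\rho$ of $\Gamma$ extends by $\rho(T)=\sum T_\alpha\otimes\rho(\alpha)$, and $\|\rho(T)\|\le\|T\|_*$.

Choose real functions $\tilde\chi_1,\dots,\tilde\chi_J\in C_c^\infty(\widetilde\cM)$, whose supports project injectively to $\cM$, such that $\sum_{j,\alpha}\tilde\chi_j(\alpha y)^2=1$. For $x\in\cM$ with a lift $\tilde x\in\operatorname{supp}\tilde\chi_i$, set
\[a^\alpha_{ij}(t,x)=\tilde\chi_i(\tilde x)\,\tilde\chi_j(\alpha^{-1}\varphi_{-t}\tilde x)\,\mathcal J_t(x),\]
and set $a^\alpha_{ij}(t,x)=0$ if there is no such lift. These blocks form a smooth $rJ\times rJ$ matrix $a^\alpha(t,x)$. On $\mathbf C^{rJ}$-valued functions on $\cM$, we define
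\[L_t^\alpha u(x)=a^\alpha(t,x)\,u(\varphi_{-t}x),\qquad L_t=\sum_\alpha L_t^\alpha\,\alpha.\]
The identity $\sum\tilde\chi_j(\alpha y)^2=1$ gives $L_tL_{t'}=L_{t+t'}$. If $x$ lies on a closed orbit $\gamma$, it also gives
\begin{equation}\label{eq:holonomy}
\sum_\alpha\Tr\rho_n(\alpha)\tr a^\alpha(\ell(\gamma),x)=(F_n(\gamma)-1)\tr\mathcal J_{\ell(\gamma)}(x).
\end{equation}

We now average in time. Fix $f_1\in C_c^\infty((1,2))$, nonnegative with integral one, and let $f(t)=t_0^{-1}f_1(t/t_0)$. Put
\[u(t)=\sum_{k\ge1}f^{*k}(t),\qquad v(t)=t\sum_{k\ge1}\frac{f^{*k}(t)}k.\]
If $\hat f$ is the Laplace transform of $f$, those of $u$ and $v$ are $\hat f/(1-\hat f)$ and $-\hat f'/(1-\hat f)$. There is $c_1>0$, depending only on $f_1$, such that the only zero of $1-\hat f(p)$ in $\re p\ge-c_1/t_0$ is a simple zero at the origin. Shifting the contour in the inversion formula shows that $u$ is bounded and that $v(t)=1+\cO(\ee^{-c_1t/t_0})$. We fix $t_0$ so small that
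\begin{equation}\label{eq:renewal}
\sum_{\gamma\in\cG}\ee^{|\gamma|}\frac{w(\gamma)}{\ell(\gamma)}\,|1-v(\ell(\gamma))|\,\ee^{-\delta_-\ell(\gamma)}<\infty,
\end{equation}
and we define
\[A(z)=\int f(t)\ee^{-zt}L_t\,\dd t,\qquad\text{so that}\qquad A(z)^k=\int f^{*k}(t)\ee^{-zt}L_t\,\dd t.\]
The element $A(z)$ is supported in a fixed ball $\{|\alpha|\le L_0\}$.

\subsection{Anisotropic Sobolev spaces}
Let $\Pi_h=\varrho(h^2\Delta_{\cM})$ for $0<h\le1$, where $\varrho\in C_c^\infty(\mathbf R;[0,1])$ equals $1$ near $0$. This operator has rank $\cO(h^{-3})$. For each $p\ge0$, the families $h^p\Pi_h$ and $h^{-p}(I-\Pi_h)$ are bounded in $\Psi^{-p}$ and in $\Psi^p$ respectively.

\begin{lem}\label{lem:space}
Let $\kappa>0$. For every large enough integer $s$, there is a Hilbert space $H^s\subset\cH\subset H^{-s}$ of $\mathbf C^{rJ}$-valued distributions with the following properties. The $L_t^\alpha$ are bounded on $\cH$, locally uniformly in $t\ge0$. The $\Pi_h$ are uniformly bounded, with trace norm $\cO_s(h^{-4})$. There is $c_s>0$ such that, for all $R\ge2$,
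\[\|(I-\Pi_{c_sR^{-2}})A(z)\|_*\le\ee^{-\kappa}\qquad(z\in\Omega_R).\]
\end{lem}

\begin{proof}
We use the escape function of Faure--Sj\"ostrand \cite[Lemma 1.2]{FS11}. It is a function $G$ on $T^*\cM$, equal to a symbol of order zero with values in $[-1,1]$ times the logarithm of a symbol comparable to $\langle\xi\rangle$. For large $|\xi|$ it is nonincreasing along the lifted flow, and it decreases at a rate at least $c>0$ in a conic neighborhood $\mathcal U$ of $\{\xi(X)=0\}$.

Let $\cH^p$ be the Sobolev space of variable order with weight $\ee^{sG}\langle\xi\rangle^p$, normed by an invertible quantization of this weight, and let $\cH=\cH^0$. We use the calculus of \cite[Appendix]{FRS08} with symbols of type $(\frac34,\frac14)$, in which each step of an expansion gains half a derivative. Operators of order $q$ map $\cH^p$ to $\cH^{p-q}$. By Egorov's theorem and the monotonicity of $G$, the propagator $\ee^{-tX}$ is bounded on every $\cH^p$. The trace norm bound holds because the inclusion $\cH^4\subset\cH$ is trace class.

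Take $Q\in\Psi^0$ with symbol in $[0,1]$, microlocally equal to the identity near $\{\xi(X)=0\}$, and whose microsupport stays in $\mathcal U$ for times $|t|\le2t_0$. Conjugate $L_t^\alpha Q$ by the weight, for $t\in[t_0,2t_0]$. The result is $\ee^{-tX}$, which is unitary on $L^2$, composed with an operator of order zero whose principal symbol is at most $\ee^{-cst_0}\sup\|a^\alpha\|$ for large $|\xi|$. Hence $L_t^\alpha Q$ is the sum of an operator of norm at most $2\ee^{-cst_0}\sup\|a^\alpha\|$ on $\cH$ and of a bounded operator $\cH\to\cH^{1/2}$.

Since $X$ is elliptic on the microsupport of $I-Q$, we can write $I-Q=XQ'+Q''$ with $Q',Q''\in\Psi^{-1}$. An integration by parts in $t$ shows that $A(z)_\alpha(I-Q):\cH\to\cH^1$ has norm $\cO_s(R)$ on $\Omega_R$. Altogether $A(z)_\alpha=A'+A''$, with
\[\|A'\|_{\cH\to\cH}\le C\ee^{-cst_0},\qquad\|A''\|_{\cH\to\cH^{1/2}}\le C_sR,\]
where $C$ is independent of $s$. Next, $\|I-\Pi_h\|_{\cH^{1/2}\to\cH}=\cO_s(h^{1/2})$. Also $\|I-\Pi_h\|_{\cH\to\cH}\le1+\cO_s(h^{1/4})$, because $I-\Pi_h$ is $\cO(h^{1/4})$ in $\Psi^{1/4}$ and its commutator with the weight gains half a derivative. As only boundedly many $\alpha$ occur, it remains to take $s$ large and then $c_s$ small.
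\end{proof}

We will fix $\kappa\ge\log4$ and $s$ in the next proof, independently of $R$. With $\Pi=\Pi_{c_sR^{-2}}$, define in $\mathcal A(\cH)$
\[S=(I-\Pi)A,\qquad K=\Pi A(I-S)^{-1},\]
so that
\begin{equation}\label{eq:IK}
I-A=(I-K)(I-S).
\end{equation}
On $\Omega_R$ we have $\|S\|_*\le\frac14$. The elements $A,K$ and their first derivatives in $z$ are bounded there, independently of $R$. The coefficients of $K$ take values in $\mathcal W=\operatorname{ran}\Pi$, which has dimension $\cO(R^6)$.

\subsection{The trace formula}
We compare flat traces with true traces by inserting a frequency cutoff that grows exponentially with time. This technique is due to Liverani and Tsujii \cite{LT06}, see also \cite{GLP13}. We apply it to each coefficient of the group algebra separately.

\begin{prop}\label{prop:factor}
If $\kappa$ is large enough, then for every $R\ge2$ there is a holomorphic map $e:\Omega_R\to\mathcal A(\mathbf C)$, with $\|e(z)\|_*\le CR^C$, such that for every cover
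\begin{equation}\label{eq:factor}
d_n(z)=\det\big(I-\rho_n(K(z))\big)\,\exp\Tr\rho_n(e(z)).
\end{equation}
In particular $d_n$ is holomorphic in $\re z>\delta_-$, and $\log|d_n|\le CnR^C$ on $\Omega_R$.
\end{prop}

\begin{proof}
For $\re z$ large, \eqref{eq:IK} and the expansion of a perturbation determinant give
\[\log\det(I-\rho_n(K))=-\sum_{k\ge1}\frac1k\Tr\rho_n(A^k-S^k).\]
Put $a(t,x)=f^{*k}(t)\ee^{-zt}\tr a^\alpha(t,x)$. Guillemin's formula \cite{Gui77}, in the form of \cite[Appendix B]{DZ16}, computes the flat trace
\[\Tr^\flat(A^k)_\alpha=\sum_{\gamma\in\cG}\frac1{|\det(I-P_\gamma)|}\int_0^{\ell^\sharp(\gamma)}a(\ell(\gamma),\varphi_tx_\gamma)\,\dd t,\]
where $x_\gamma$ is any point of $\gamma$. By \eqref{eq:weight} and \eqref{eq:holonomy},
\[\sum_{k\ge1}\frac1k\sum_\alpha\Tr\rho_n(\alpha)\Tr^\flat(A^k)_\alpha=\sum_{\gamma\in\cG}(F_n(\gamma)-1)\frac{w(\gamma)}{\ell(\gamma)}v(\ell(\gamma))\ee^{-z\ell(\gamma)}.\]
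So \eqref{eq:factor} holds for $\re z$ large with
\[e=-\sum_{k,\alpha}\frac{e_{k,\alpha}}k\,\alpha-\sum_{\gamma\in\cG}\frac{w(\gamma)}{\ell(\gamma)}\big(1-v(\ell(\gamma))\big)\ee^{-z\ell(\gamma)}\,\gamma,\]
where $e_{k,\alpha}=\Tr^\flat(A^k)_\alpha-\Tr(A^k-S^k)_\alpha$. The second sum is controlled on $\Omega_R$ by \eqref{eq:renewal}. In the first, $|\alpha|\le L_0k$. Fix $\kappa_0$ such that $\sum_{|\alpha|\le L_0k}\ee^{|\alpha|}\le\ee^{(\kappa_0-1)k}$ for all $k\ge1$. It is enough to show that
\begin{equation}\label{eq:ek}
|e_{k,\alpha}|\le CR^C\ee^{-\kappa_0k}\qquad\text{on }\Omega_R.
\end{equation}
For $0<h\le1$ we split
\begin{align*}
e_{k,\alpha}&=\big[\Tr^\flat(A^k)_\alpha-\Tr\Pi_h(A^k)_\alpha\big]+\Tr\Pi_h(S^k)_\alpha-\Tr(I-\Pi_h)(A^k-S^k)_\alpha\\
&=:\mathrm{(I)}+\mathrm{(II)}-\mathrm{(III)}.
\end{align*}
Below, $C_1$ denotes a large constant independent of $s$ and $\kappa$.

\emph{Term }(I). We have $\Tr\Pi_h(A^k)_\alpha=\iint a(t,x)\Pi_h(\varphi_{-t}x,x)\,\dd x\,\dd t$. Since $\Pi_h\to I$ in $\Psi^1$, the kernels converge in the topology of distributions with prescribed wavefront set, and this trace tends to the flat trace as $h\to0$ (see \cite[\S2.4]{DZ16}).

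The difference $\Pi_{h/2}-\Pi_h$ is a semiclassical operator microsupported in $|\xi|\asymp1$. In charts, and modulo $\cO(h^\infty)\|a\|_{L^1}$, its contribution is $h^{-3}$ times an oscillatory integral in $(t,x,\xi)$ with phase $\langle\varphi_{-t}x-x,\xi\rangle/h$. The amplitude has $C^4$ norm $\cO(R^4\ee^{Ck})$, and the derivatives of order at most $5$ of $\langle\varphi_{-t}x-x,\xi\rangle$ are $\cO(\ee^{Ck})$. The gradient of this function has components
\[\varphi_{-t}x-x,\qquad-\xi(X),\qquad(\dd\varphi_{-t}^\top-I)\xi.\]
We claim that its norm is at least $\ee^{-Ck}$. At a periodic point, hyperbolicity bounds the last two components from below by a uniform constant. If the first component is smaller than $\ee^{-C'k}$ with $C'$ large, then by the Anosov closing lemma $(t,x)$ is $\cO(\ee^{-C'k})$-close to a periodic pair, and half of this lower bound persists. This proves the claim. Four integrations by parts bound the contribution by $CR^4h\,\ee^{C_1k}$. Summing over dyadic scales,
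\[|\mathrm{(I)}|\le CR^4h\,\ee^{C_1k}.\]

\emph{Term }(II). Lemma \ref{lem:space} gives $|\mathrm{(II)}|\le C_sh^{-4}\ee^{-\kappa k}$.

\emph{Term }(III). Write $A^k-S^k=\sum_{j=0}^{k-1}A^j\,\Pi\,AS^{k-1-j}$ and read each term from the right. We have $\|AS^{k-1-j}\|_*\le C_s$. The operator $\Pi:\cH\to H^{2s}$ has trace norm at most $C_sR^{C_s}$. The derivatives of order at most $2s$ of $\varphi_{-t}$ and $a^\alpha(t,\cdot)$ are $\cO_s(\ee^{Cst})$, so the norms on $H^{2s}$ of the coefficients of $A^j$ add up to at most $C_s\ee^{Csk}$. Finally $I-\Pi_h:H^{2s}\to H^s\subset\cH$ has norm $\cO_s(h^s)$. Hence
\[|\mathrm{(III)}|\le C_sR^{C_s}h^s\ee^{C_1sk}.\]

Take $h=\ee^{-(C_1+\kappa_0)k}$ and $\kappa\ge4C_1+5\kappa_0$, and fix a corresponding $s$. The three bounds give \eqref{eq:ek}. The last assertion follows because the determinant in \eqref{eq:factor} is that of a bounded matrix of size $(n-1)\dim\mathcal W$.
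\end{proof}

\subsection{The inverse on the universal cover}

\begin{prop}\label{prop:inverse}
For $z\in\Omega_R$ with $\re z\ge\delta+\eps$, where $0<\eps\le\frac12$, the operator $I-\rho_\infty(A(z))$ is invertible, with inverse of norm at most $C(R/\eps)^C$.
\end{prop}

\begin{proof}
Let $\mathcal K$ be the union of the supports of the $\tilde\chi_j$. By \eqref{eq:cocycle}, the norm of $L_t^\alpha:L^\infty\to L^1$ is $\cO(v_{\alpha^{-1}}(t))$. The operator $\Pi$ maps $\cH\to L^\infty$ and $L^1\to\cH$ with norms $\cO(R^C)$. Hence $\|\Pi L_t^\alpha\Pi\|\le CR^Cv_{\alpha^{-1}}(t)$.

The group $\Gamma$ has the rapid decay property \cite{Jol90}: a function supported in the ball of radius $q$ acts on $\ell^2(\Gamma)$ by convolution with norm at most $C(1+q)^C$ times its $\ell^2$ norm. We apply this to $\alpha\mapsto\|\Pi L_t^\alpha\Pi\|$, whose convolution operator dominates $\rho_\infty(\Pi L_t\Pi)$ pointwise. Lemma \ref{lem:l2} yields
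\[\|\rho_\infty(\Pi L_t\Pi)\|\le CR^C(1+t)^C\ee^{\delta t}.\]
Therefore $U(z)=\int_0^\infty u(t)\ee^{-zt}\rho_\infty(\Pi L_t\Pi)\,\dd t$ is holomorphic for $\re z>\delta$, and its norm is at most $C(R/\eps)^C$ for $\re z\ge\delta+\eps$.

We omit $\rho_\infty$ and put $N=(I-S)^{-1}$. For $\re z$ large, $U=\Pi A(I-A)^{-1}\Pi$. Since $A-S=\Pi A$, two uses of the resolvent identity give
\[(I-A)^{-1}=N+N\Pi AN+NUAN.\]
The right-hand side is holomorphic in $\Omega_R\cap\{\re z>\delta\}$. By analytic continuation it is a two-sided inverse of $I-A$ on this set, and it satisfies the stated bound.
\end{proof}

\section{Linear statistics on random covers}\label{sec:stat}

\subsection{Two results on the model}
We use the following theorems, both in their qualitative form.

\begin{thm}[{\cite[Theorem 1.1]{MPvH25}}]\label{thm:strong}
For every $T\in\mathbf C[\Gamma]$, we have $\|\rho_n(T)\|\to\|\rho_\infty(T)\|$ in probability.
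\end{thm}

As a consequence, $\|\rho_n(T)\|\le\|\rho_\infty(T)\|+o(1)$ in probability for all $T\in\mathcal A(\mathfrak h)$ when $\dim\mathfrak h<\infty$. Indeed, any subsequence has a further subsequence along which the convergence is almost sure for all $T$. The $\rho_n$ then define a $*$-homomorphism from $C^*_{\rm red}(\Gamma)$ to the quotient $\prod\mathrm M_{n-1}/\bigoplus\mathrm M_{n-1}$, and $*$-homomorphisms are completely contractive.

\begin{thm}[{\cite[\S1.2]{Mao23a}}]\label{thm:maoz}
For all $\alpha_1,\dots,\alpha_m\in\Gamma\setminus\{1\}$, we have $\E\prod_jF_n(\alpha_j)\to\E\prod_jF_\infty(\alpha_j)$.
\end{thm}

\subsection{The Poisson series}
Writing $\ell=\ell(\gamma)$, we decompose $\Phi_\infty=\Phi^1+\Phi^2+\Phi^3$, where
\[\Phi^1(z)=2\sum_{\gamma\in\cG_0}(Z_{\gamma,1}-1)w(\gamma)\ee^{-z\ell},\qquad\Phi^2(z)=2\sum_{\gamma\in\cG_0}w(\gamma^2)\ee^{-2z\ell}.\]
The term $\Phi^2$ is the mean contribution of squares, since $\E F_\infty(\gamma^2)=2$. Thus $\Phi^3$ consists of the centered contribution of squares and of all higher powers.

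\begin{lem}\label{lem:poisson}
Let $m\ge2$. The series $\Phi^1$ and $\Phi^2$ converge in $L^m$, locally uniformly on $\re z>\delta$. The series $\Phi^3$ converges uniformly, and is bounded in $L^m$, on $\re z\ge\delta-c_0/10$.
\end{lem}

\begin{proof}
By \eqref{eq:weight}, $w(\gamma^j)\ee^{-j\delta\ell}\asymp\ell\,\omega(\gamma)^j$ uniformly in $j$. If the $\xi_\gamma$ are independent, centered and bounded in $L^m$, the Marcinkiewicz--Zygmund inequality gives $\|\sum a_\gamma\xi_\gamma\|_{L^m}^2\lesssim\sum|a_\gamma|^2$. Both $\Phi^1$ and $\Phi^2$ are therefore controlled by $\sum\ell^2\omega^2\ee^{-2(\re z-\delta)\ell}$, which converges by Lemma \ref{lem:window}.

Let $\re z\ge\delta-c_0/10$. The centered squares are controlled in the same way by $\sum\ell^2\omega^4\ee^{2c_0\ell/5}\le\sum\ell^2\omega^2\ee^{-c_0\ell}$. For $j\ge3$ we use $\|F_\infty(\gamma^j)\|_{L^m}\lesssim j^2$ and $\omega^j\ee^{jc_0\ell/10}\le\omega^2\ee^{-jc_0\ell/5}$, which give absolute convergence.
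\end{proof}

\subsection{The polynomial method}
The next proposition extends to products of traces the effective expansion proved for one trace in \cite{MPvH25}. Related expansions, including the case of two traces, appear in \cite{KT26}. We prove it in Appendix \ref{app}.

\begin{prop}\label{prop:expansion}
Fix $m\ge1$. There is $C$ such that, for every integer $q\ge2$ and all $\alpha_1,\dots,\alpha_m\in\Gamma\setminus\{1\}$ with $\sum|\alpha_j|\le q$, some polynomial $p$ of degree at most $3q$ satisfies
\[\Big|\E\prod_{j=1}^m(F_n(\alpha_j)-1)-p(1/n)\Big|\le n^{-q}\qquad\text{for all }n\ge(Cq)^C.\]
\end{prop}

Fix $L_1,\Lambda\ge1$. We call a triple $(B,H,\theta)$ \emph{admissible} if $B,H\in\mathcal A(\mathfrak h)$ for some $\mathfrak h$, $\|B\|_{\rm tr}<\infty$, the element $H$ is self-adjoint and supported in $|\alpha|\le L_1$, $\|H\|_*\le\Lambda$, and $\theta\in C^\infty([-\Lambda,\Lambda])$. Its centered statistic is
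\[Y_n(B,H,\theta)=\Tr\big[\rho_n(B)\theta(\rho_n(H))\big]-(n-1)\Tr_\Gamma\big[\rho_\infty(B)\theta(\rho_\infty(H))\big].\]
Here $\Tr_\Gamma$ is the trace of the diagonal block at the identity of $\Gamma$. The complex conjugate of $Y_n(B,H,\theta)$ is $Y_n(B^*,H,\bar\theta)$.

\begin{prop}\label{prop:poly}
There are $C,N$, depending only on $m,L_1,\Lambda$ and $\Gamma$, with the following property. For any $m$ admissible triples, the moment $\mathfrak m_n=\E\prod_jY_n(B_j,H_j,\theta_j)$ has a limit $\mathfrak m$, and for all $n\ge2$,
\[|\mathfrak m|+n|\mathfrak m_n-\mathfrak m|\le C\prod_{j=1}^m\|B_j\|_{\rm tr}\|\theta_j\|_{C^N}.\]
\end{prop}

\begin{proof}
We follow the scheme of \cite{CGTV24,MPvH25}. Suppose first that $B_j$ has a single coefficient, of trace norm one, at some $\beta_j\in\Gamma$, and that $\theta_j=T_{k_j}(\cdot/\Lambda)$ is a Chebyshev polynomial. Put $q=2+\sum_j(|\beta_j|+L_1k_j)$. On the one hand, $|Y_n(B_j,H_j,\theta_j)|\le2n$. On the other hand,
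\[Y_n(B_j,H_j,\theta_j)=\sum_{\alpha\ne1}\Tr\big(B_j\theta_j(H_j)\big)_\alpha\,(F_n(\alpha)-1),\]
and the absolute values of these coefficients add up to at most $3^{k_j}$. By Proposition \ref{prop:expansion}, there is a polynomial $p$ of degree at most $3q$ such that
\[|\mathfrak m_n-p(1/n)|\le3^qn^{-q}\le1/n\qquad\text{for }n\ge n_0:=\lceil(Cq)^C\rceil.\]

The polynomial $P(x)=x^mp(x)$ has degree at most $D=3q+m$ and is bounded by $2^m+1$ at the points $1/n$, $n\ge n_0$. These points are $n_0^{-2}$-dense in $[0,1/n_0]$. On this interval, Markov's inequality reads $\sup|P'|\le2D^2n_0\sup|P|$. We may assume that $n_0\ge4D^2$, and then $\sup|P|\le2(2^m+1)$. Iterating Markov's inequality bounds $P^{(m)}$ and $P^{(m+1)}$ by $Cq^C$. Taylor's formula now gives $|p(0)|\le Cq^C$ and $|p(1/n)-p(0)|\le Cq^C/n$ for $n\ge n_0$. For $n<n_0$ we simply use $|\mathfrak m_n|\le(2n_0)^m$. Thus $\mathfrak m=p(0)$ and
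\[|\mathfrak m|+n|\mathfrak m_n-\mathfrak m|\le Cq^C\le C\prod_j\ee^{|\beta_j|}(1+k_j)^C.\]
The general case follows by multilinearity, since the $k$-th Chebyshev coefficient of $\theta$ is $\cO_N\big((1+k)^{-N}\|\theta\|_{C^N}\big)$.
\end{proof}

\section{Comparison with the Poisson model}\label{sec:model}

We now prove Theorem \ref{thm:model}. Fix $R$ and $\eps$, write $\cD=\cD(R,\eps)$ and $\Theta=R/\eps$, and apply \S\ref{sec:det} with $R+1$ in place of $R$. The element
\[H(z)=(I-A(z))^*(I-A(z))\]
is self-adjoint. Its support, its norm and its Lipschitz constant in $z\in\cD$ are bounded independently of $R$.

\subsection{Absence of small singular values}

\begin{lem}\label{lem:qual}
There is $\sigma=(C\Theta)^{-C}\le\frac1{32}$ such that, for each fixed $z\in\cD$, we have $\rho_\infty(H(z))\ge4\sigma$ and $\mathbf P\big(\rho_n(H(z))\ge4\sigma\big)\to1$.
\end{lem}

\begin{proof}
Let $K_0\in\mathcal A(\mathcal W)$ be the restriction of $K$ to $\mathcal W$. In any unitary representation, $I-K$ is invertible if and only if $I-K_0$ is. In that case $(I-K_0)^{-1}$ is a restriction of $(I-K)^{-1}$, and $(I-K)^{-1}=I+(I-K_0)^{-1}K$. With \eqref{eq:IK}, this shows that
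\begin{equation}\label{eq:compare}
\|(I-\rho(A))^{-1}\|\asymp\|(I-\rho(K_0))^{-1}\|,
\end{equation}
with constants independent of $\rho$ and $R$. For $\rho_\infty$, both sides are at most $C\Theta^C$ by Proposition \ref{prop:inverse}. Since $\mathcal W$ has finite dimension, we may apply Theorem \ref{thm:strong} to $C'-(I-K_0)^*(I-K_0)$ for a large constant $C'$. With probability tending to one, the least singular value of $I-\rho_n(K_0)$ is at least half that of $I-\rho_\infty(K_0)$. Now use \eqref{eq:compare} again.
\end{proof}

The polynomial method makes this lemma quantitative. Define
\[\cE_n=\{\rho_n(H(z))\ge\sigma\ \text{for all }z\in\cD\}.\]

\begin{proof}[Proof of Theorem \ref{thm:model}, item \textup{(i)}]
Fix $z\in\cD$. Take a smooth function $\theta_0$ with values in $[0,1]$, equal to $1$ below $2\sigma$ and to $0$ above $3\sigma$, with $\|\theta_0\|_{C^N}\lesssim\sigma^{-N}$. Let $B=(\Pi A)^*(\Pi A)$, so that $\|B\|_{\rm tr}\lesssim R^6$. Since $\theta_0(\rho_\infty(H))=0$,
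\[Y_n:=Y_n(B,H,\theta_0)=\big\|\rho_n(\Pi A)\,\theta_0(\rho_n(H))^{1/2}\big\|_{\rm HS}^2\ge0.\]
By Lemma \ref{lem:qual}, $Y_n=0$ with probability tending to one. By Proposition \ref{prop:poly} with $m=2$, the sequence $(Y_n)$ is bounded in $L^2$. Hence $\E Y_n\to0$. Proposition \ref{prop:poly} with $m=1$ now gives $\E Y_n\le C\Theta^C/n$.

Suppose that $\rho_n(H)$ has spectrum below $2\sigma$, and let $\phi$ be a unit vector in the spectral subspace of $[0,2\sigma)$. From $\Pi A=I-S-(I-A)$ we get
\[\|\rho_n(\Pi A)\phi\|\ge1-\tfrac14-\sqrt{2\sigma}\ge\tfrac12,\]
so $Y_n\ge\frac14$. This event therefore has probability at most $C\Theta^C/n$.

For $\re z$ larger than a constant, $\|A(z)\|_*\le\frac12$ and $\rho_n(H(z))\ge\frac14$ for every cover. The rest of $\cD$ has a $c\sigma$-dense subset with $\cO(R\sigma^{-2})$ points. A union bound and the Lipschitz property give $\mathbf P(\cE_n^c)\le C\Theta^C/n$.

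On $\cE_n$, the operator $I-\rho_n(A)$ is bounded below by $\sqrt\sigma$. It has index zero by \eqref{eq:IK}, so it is invertible. By \eqref{eq:compare}, all singular values of $I-\rho_n(K_0)$ are at least $c\sqrt\sigma$. The lower bound on $\log|d_n|$ follows from \eqref{eq:factor}.
\end{proof}

\subsection{Moments of the logarithmic derivative}

\begin{proof}[Proof of Theorem \ref{thm:model}, item \textup{(ii)}]
Take a smooth function $\theta_1$ equal to $1/x$ for $x\ge\sigma$, with $\|\theta_1\|_{C^N}\lesssim\sigma^{-N-1}$. Where $I-A$ is invertible, $(I-K)^{-1}=(I-S)H^{-1}(I-A)^*$. Differentiating \eqref{eq:factor}, we find that on $\cE_n$, for $z\in\cD$,
\[\Phi_n(z)=\Tr\big[\rho_n(B(z))\,\theta_1(\rho_n(H(z)))\big]+\Tr\rho_n(e'(z)),\]
where $B=-(I-A)^*K'(I-S)$. Both $\|B\|_{\rm tr}$ and $\|e'\|_*$ are at most $CR^C$. Set
\[Y_n(z)=Y_n(B(z),H(z),\theta_1)+Y_n(e'(z),0,1).\]
On $\cE_n$ we then have $\Phi_n(z)=Y_n(z)+(n-1)\mathfrak c(z)$, where
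\[\mathfrak c=\Tr_\Gamma\rho_\infty(e')-\Tr_\Gamma\big[\rho_\infty(K')(I-\rho_\infty(K))^{-1}\big]\]
is deterministic, continuous on $\cD$ and holomorphic in its interior.

\emph{The centering vanishes.} For $\re z$ large, the element $B^0(z)=\sum_{\gamma\in\cG}w(\gamma)\ee^{-z\ell(\gamma)}\gamma$ belongs to $\mathcal A(\mathbf C)$, and \eqref{eq:dn} reads
\begin{equation}\label{eq:far}
\Phi_n(z)=Y_n(B^0(z),0,1).
\end{equation}
For such $z$, both $\Phi_n(z)$ and $Y_n(z)$ are bounded in $L^2$ as $n\to\infty$, by Proposition \ref{prop:poly}. Since $\mathbf P(\cE_n)\to1$, this forces $\mathfrak c(z)=0$. By holomorphy, $\mathfrak c$ vanishes on $\cD$.

\emph{The rate.} Let $\mathfrak m(z_1,\dots,z_m)=\lim_n\E\prod_jY_n(z_j)$. Proposition \ref{prop:poly} bounds the error in this limit by $C_m\Theta^{C_m}/n$, and bounds $\E\prod_j|Y_n(z_j)|^2$ by $C_m\Theta^{C_m}$. The Cauchy--Schwarz inequality controls the contribution of $\cE_n^c$, and we obtain
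\begin{equation}\label{eq:rate}
\E\Big[\mathbf 1_{\cE_n}\prod_j\Phi_n(z_j)\Big]=\mathfrak m(z_1,\dots,z_m)+\cO_m\big(\Theta^{C_m}n^{-1/2}\big)
\end{equation}
uniformly on $\cD^m$.

\emph{The limit.} The event $\cE_n$ does not depend on the $z_j$. So the left-hand side of \eqref{eq:rate} is continuous on $\cD^m$ and holomorphic in the interior, and the same is true of its uniform limit $\mathfrak m$. When all the $\re z_j$ are large, we can compute $\mathfrak m$ from \eqref{eq:far}. The indicator can again be dropped by Cauchy--Schwarz. By Proposition \ref{prop:poly}, the error made by truncating the series $B^0(z_j)$ is small uniformly in $n$. Theorem \ref{thm:maoz} applies to the truncated series, and therefore $\mathfrak m=\E\prod_j\Phi_\infty(z_j)$ for large $\re z_j$. By Lemma \ref{lem:poisson} and analytic continuation, this identity holds on all of $\cD^m$.
\end{proof}

\section{Zeros near the critical line}\label{sec:zeros}

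Fix an integer $k\ge1$ and let $0<\eps\le\eta\le\frac12$. For $n\le\infty$ and $y,\tau\in\mathbf R$, we define
\[\Psi_n(y)=\eps^{k+1}\Phi_n^{(k)}(\delta+\eps+\ii y),\qquad I_n(\tau)=\int_{-1}^1|\Psi_n(\tau+\eta y)|^2(1-|y|)\,\dd y.\]
In this section, implied constants may depend on $k$ but not on $\tau$.

\subsection{Concentration in the Poisson model}
The average over frequencies makes $I_\infty(\tau)$ concentrate. We discard pairs of geodesics with distant lengths and control the others by a local counting bound, as is done for Laplace eigenvalues in \cite{Moy24} (see also \cite{RW23,Mao23b}).

\begin{lem}\label{lem:conc}
For $\eps$ small there is a number $\mathfrak a\asymp1$, depending on $k$ and $\eps$, such that $\E(I_\infty(\tau)-\mathfrak a)^2\lesssim\eps/\eta$.
\end{lem}

\begin{proof}
Write $\Psi_\infty=\Psi^1+\Psi^2+\Psi^3$ according to Lemma \ref{lem:poisson}, and let $\ell=\ell(\gamma)$, $\ell'=\ell(\gamma')$. Then
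\[\Psi^1(y)=\sum_{\gamma\in\cG_0}p_\gamma(Z_{\gamma,1}-1)\ee^{-\ii y\ell},\qquad\Psi^2(y)=\sum_{\gamma\in\cG_0}q_\gamma\ee^{-2\ii y\ell},\]
with real coefficients satisfying
\[|p_\gamma|\asymp(\eps\ell)^{k+1}\ee^{-\eps\ell}\omega(\gamma),\qquad|q_\gamma|\asymp(\eps\ell)^{k+1}\ee^{-2\eps\ell}\omega(\gamma)^2.\]
Lemma \ref{lem:window} gives
\[\mathfrak a:=\sum_\gamma p_\gamma^2\asymp1,\qquad\sum_\gamma|q_\gamma|\lesssim1,\qquad\sup_T\sum_{T<\ell\le T+1}\big(p_\gamma^2+|q_\gamma|\big)\lesssim\eps.\]
The Fourier transform $W$ of $(1-|y|)_+$ is real and even, with $W(0)=1$ and $|W(x)|\lesssim(1+x^2)^{-1}$. Hence, uniformly in $\ell$,
\begin{equation}\label{eq:close}
\sum_{\gamma'}\frac{p_{\gamma'}^2+|q_{\gamma'}|}{1+\eta^2(\ell-\ell')^2}\lesssim\frac\eps\eta.
\end{equation}

Denote by $\|\Psi\|^2$ the weighted mean square that defines $I_\infty(\tau)$. We have
\[\|\Psi^1\|^2=\sum_{\gamma,\gamma'}p_\gamma p_{\gamma'}\cos(\tau(\ell-\ell'))\,W(\eta(\ell-\ell'))\,(Z_{\gamma,1}-1)(Z_{\gamma',1}-1).\]
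This is a quadratic form in independent centered variables with variance one and bounded fourth moment. Its mean is $\mathfrak a$, and its variance is at most
\[C\sum_{\gamma,\gamma'}p_\gamma^2p_{\gamma'}^2W(\eta(\ell-\ell'))^2\lesssim\eps/\eta\]
by \eqref{eq:close}. Expanding the square in the same way gives $\|\Psi^2\|^2\lesssim\eps/\eta$. Lemma \ref{lem:poisson} and Cauchy's estimates give $\E\|\Psi^3\|^4\lesssim\eps^{4(k+1)}$. Finally,
\[\big|I_\infty(\tau)-\|\Psi^1\|^2\big|\le2\|\Psi^1\|\,\|\Psi^2+\Psi^3\|+\|\Psi^2+\Psi^3\|^2,\]
and the right-hand side has second moment $\cO(\eps/\eta)$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:res} and \ref{thm:zeta}}
We first prove both assertions for the zeros of $d_n$ and the line $\re z=\delta$. Set
\[\eps=n^{-8b},\qquad\eta=n^{-4b},\qquad R=n^b+2,\qquad\cE_n=\cE_n(R,\eps/2).\]
Choose $b>0$ so small that $\mathbf P(\cE_n^c)$ and the errors in Theorem \ref{thm:model} for $m\le4$ are $\cO(n^{-4b})$. We also require that the upper bound on $\log|d_n|$ in Proposition \ref{prop:factor} and the lower bound in Theorem \ref{thm:model} be $\cO(n^2)$ in absolute value. These conditions do not involve $k$, and we now fix $k=\lceil1/b\rceil$. We may assume that $n$ is large.

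On $\cE_n$ the function $d_n$ has no zero in $\cD(R,\eps/2)$. This is the first assertion.

For the second, let $\mathcal T$ be the set of $\tau\in n^{-b}\mathbf Z$ with $|\tau|\le n^b+1$. By Cauchy's formula, $\Psi_n(y)$ is the integral of $\Phi_n$ against a measure of mass $\cO(1)$ on the circle of radius $\eps/2$ centered at $\delta+\eps+\ii y$. Moreover $\overline{\Phi_n(z)}=\Phi_n(\bar z)$ for all $n\le\infty$. So Theorem \ref{thm:model} with $m=2$ and $m=4$, together with Lemma \ref{lem:conc}, gives for $\tau\in\mathcal T$
\[\E\big[\mathbf 1_{\cE_n}(I_n(\tau)-\mathfrak a)^2\big]=\E(I_\infty(\tau)-\mathfrak a)^2+\cO(n^{-4b})=\cO(n^{-4b}).\]
The set $\mathcal T$ has $\cO(n^{2b})$ points. By Chebyshev's inequality, with probability $1-\cO(n^{-2b})$ the event $\cE_n$ holds and
\begin{equation}\label{eq:large}
I_n(\tau)\ge\mathfrak a/2\qquad\text{for all }\tau\in\mathcal T.
\end{equation}

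Consider such a cover. Suppose that, for some $\tau\in\mathcal T$, the function $d_n$ has no zero in the disc of radius $8\eta$ centered at $\delta+\ii\tau$. Let $z_1=\delta+\eta+\ii\tau$, which belongs to $\cD(R,\eps/2)$. The function $\log(d_n(z)/d_n(z_1))$ is holomorphic on $|z-z_1|<7\eta$ and vanishes at $z_1$. Its real part is at most $Cn^2$ there. By the Borel--Carath\'eodory inequality, its modulus is $\cO(n^2)$ on $|z-z_1|\le4\eta$. The points $\delta+\eps+\ii(\tau+\eta y)$, $|y|\le1$, are within $2\eta$ of $z_1$. Cauchy's estimates therefore give
\[|\Psi_n(\tau+\eta y)|\lesssim n^2(\eps/\eta)^{k+1}\le n^{-2},\]
which contradicts \eqref{eq:large}.

Hence $d_n$ has a zero within $8\eta\le\frac12n^{-b}$ of $\delta+\ii\tau$ for every $\tau\in\mathcal T$. Every point of $[-n^b,n^b]$ is within $\frac12n^{-b}$ of $\mathcal T$, so the second assertion follows. In case (R), this is Theorem \ref{thm:res}.

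For Theorem \ref{thm:zeta}, observe that $\tr P_\gamma=|\det(I-P_\gamma)|+2$. With superscripts indicating the case, this gives
\[\frac{\zeta_{M_n}}{\zeta_M}=\frac{d_n^{\rm(Z)}}{\big(d_n^{\rm(R)}\big)^2}.\]
Since $\Pr(-\psi^u)=0$, the series defining $\log d_n^{\rm(R)}$ converges absolutely for $\re z>0$. In this half-plane, $\zeta_{M_n}/\zeta_M$ is thus holomorphic and has the same zeros as $d_n^{\rm(Z)}$. As $h_{\rm top}>0$, the theorem follows from case (Z). \qed

\appendix

\section{Joint moments of fixed points}\label{app}

We prove Proposition \ref{prop:expansion}. The plan is that of \cite{MP23,MPvH25}: expand in irreducible characters of $\mathfrak S_n$, discard the large ones, and show that the others contribute a rational function of $n$. We only need crude bounds, for which short arguments are available.

Represent the $\alpha_j$ by words of total length at most $q$. Let $W$ be the product of the numbers of fixed points of some of these words, viewed as a function of $\boldsymbol\sigma\in\mathfrak S_n^{2g}$. Let $\mathsf r=\mathsf r(\boldsymbol\sigma)$ be the surface relator, a product of $g$ commutators, and let $\E^0$ be the uniform average over $\mathfrak S_n^{2g}$. Expanding $\mathbf 1_{\mathsf r=1}$ in the irreducible characters $\chi_\lambda$, of dimensions $d_\lambda$, we get
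\[\E W=\frac{\Sigma(W)}{\Sigma(1)},\qquad\Sigma(W)=\sum_{\lambda\vdash n}d_\lambda\,\E^0[W\chi_\lambda(\mathsf r)],\qquad\Sigma(1)=\sum_{\lambda\vdash n}d_\lambda^{2-2g}.\]
Put $D=(7g+3)q$. Let $\Sigma^{\rm main}$ be the part of the sum over diagrams with at most $D$ boxes outside the first row or outside the first column, and let $\Sigma^{\rm tail}$ be the rest. Throughout, $n\ge(Cq)^C$ with $C$ large.

\subsection{The tail}

\begin{lem}\label{lem:commutator}
Let $G_0$ be a subgroup of index $\iota$ of a finite group $G$, and let $\pi$ be an irreducible unitary representation of $G$, of dimension $d$. For $x,y\in G$ and independent uniform $s,t\in G_0$, we have $\|\E\,\pi([xs,yt])\|\le\iota^6d^{-2}$.
\end{lem}

\begin{proof}
Decompose the space orthogonally into irreducible $G_0$-modules $V_a$, of dimensions $d_a$. By Frobenius reciprocity $d_a\ge d/\iota$, so there are at most $\iota$ summands. Write $a\sim a'$ if $V_a\simeq V_{a'}$, and let $e_{aa'}:V_{a'}\to V_a$ be isometric intertwiners with $e_{a'a}=e_{aa'}^*$, extended by zero. Schur's relations give, for any operators $Y$ and $Z$,
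\begin{align*}
\E\,\pi(t)Y\pi(t)^{-1}&=\sum_{a\sim a'}\frac{\Tr(e_{a'a}Y)}{d_a}e_{aa'},\\
\E\,\Tr(\pi(s)^{-1}Z)\,\pi(s)&=\sum_{a\sim a'}\frac{e_{aa'}Ze_{a'a}}{d_a}.
\end{align*}
Up to unitary factors on both sides, the operator to be bounded is the average of $\pi(s)\pi(y)\pi(t)\pi(s^{-1}x^{-1})\pi(t)^{-1}$. By the first formula, this equals
\[\sum_{a\sim a'}\frac1{d_a}\,\E\big[\Tr\big(\pi(s)^{-1}\pi(x)^{-1}e_{a'a}\big)\pi(s)\big]\,\pi(y)e_{aa'}.\]
By the second, each expectation has norm at most $\iota^3/d$. There are at most $\iota^2$ terms, and $1/d_a\le\iota/d$.
\end{proof}

The function $W$ is a sum of at most $n^q$ indicators, one for each labeling by $\{1,\dots,n\}$ of the vertices of the cycles that spell the words. Each indicator depends only on the restrictions of the $2g$ permutations to a set of $q$ points. It is thus a function of their left cosets modulo the pointwise stabilizer of this set, a subgroup of index at most $n^q$. Conditionally on these cosets, the $g$ commutators are independent. Lemma \ref{lem:commutator} gives
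\[d_\lambda\,\big|\E^0[W\chi_\lambda(\mathsf r)]\big|\le d_\lambda\cdot n^q\cdot d_\lambda\big(n^{6q}d_\lambda^{-2}\big)^g\le n^{7gq}d_\lambda^{-2}.\]

Let $j=n-\max(\lambda_1,\lambda_1')$. At most $2^{j+1}$ diagrams have a given $j$. If $j\le n/3$, then $d_\lambda\ge\binom{n-j}j\ge(2n/3j)^j$. To see this, put $1,\dots,j$ at the beginning of the long row and choose freely which $j$ of the other entries lie outside it. If $j>n/3$, then $d_\lambda\ge(1+c)^n$ for an absolute constant $c>0$ \cite[Proposition 2.4]{LS04}. Therefore
\[\sum_{\lambda:\ j>D}d_\lambda^{-2}\le2\sum_{D<j\le n/3}\Big(\frac{9j^2}{2n^2}\Big)^j+\ee^{C\sqrt n}(1+c)^{-2n}\le n^{-D},\]
as one checks by splitting the middle sum at $j=n^{1/4}$. We have shown that
\begin{equation}\label{eq:tail}
|\Sigma^{\rm tail}(W)|\le n^{-3q},\qquad0\le\Sigma^{\rm tail}(1)\le n^{-D}.
\end{equation}

\subsection{The main term}
Since $\mathsf r$ is an even permutation, a diagram and its transpose contribute equally. So $\Sigma^{\rm main}$ is twice the sum over $\lambda=(n-|\mu|,\mu)$ with $|\mu|\le D$. Put $N=q+4gD$ and $x=1/n$.

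By the Jacobi--Trudi formula, $\chi_\lambda$ is a signed sum of at most $(D+1)!$ permutation characters, which are indexed independently of $n$. Each of them counts tuples of disjoint invariant subsets, of prescribed sizes $\nu_i$ with $\nu=\sum\nu_i\le D$. Its value at $\mathsf r$ is the average, over $\varpi\in\prod\mathfrak S_{\nu_i}$, of the number of injections $\jmath:\{1,\dots,\nu\}\to\{1,\dots,n\}$ with $\mathsf r\jmath=\jmath\varpi$.

The product of such a number with $W$ counts labelings of a fixed graph with at most $N$ vertices and $N$ edges, which are compatible with $\boldsymbol\sigma$ and injective on some prescribed vertices. Group the labelings according to the partition of the vertices that they induce. There are at most $N^N$ partitions. Each contributes to $\E^0$ either $0$ or
\[\frac{(n)_{k_0}}{\prod_{i=1}^{2g}(n)_{k_i}},\qquad k_0\le N,\quad k_1+\dots+k_{2g}\le N,\]
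where $(n)_k$ is the falling factorial, $k_0$ is the number of blocks, and $k_i$ is the number of distinct values prescribed for the $i$-th permutation.

By the hook formula, $d_\lambda$ is a product of $|\mu|$ factors $n-a$, with $0\le a<2D$, divided by an integer that is at most $|\mu|!$ and does not depend on $n$. Consequently $\Sigma^{\rm main}(W)$ and $\Sigma^{\rm main}(1)$ are fixed rational functions of $x$. On the complex disc $|x|\le1/(CN^2)$, the function $x^{2N}\Sigma^{\rm main}(W)$ is holomorphic and bounded by $(CN)^{CN}$. On the same disc $|d_\lambda^{-1}|\le(2D|x|)^{|\mu|}$, so $\Sigma^{\rm main}(1)$ is holomorphic and $|\Sigma^{\rm main}(1)-2|\le1$.

The quotient $f_W=\Sigma^{\rm main}(W)/\Sigma^{\rm main}(1)$ is thus holomorphic on this disc, except for a possible pole at $0$, and it is bounded by $(CN)^{CN}$ on the boundary. Since $0\le W\le n^q$, \eqref{eq:tail} gives
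\[|\E W-f_W(1/n)|=\frac{\big|\Sigma^{\rm tail}(W)-\Sigma^{\rm tail}(1)\,\E W\big|}{\Sigma^{\rm main}(1)}\le n^{-q-1}.\]
By Theorem \ref{thm:maoz}, $\E W$ stays bounded as $n\to\infty$, so $f_W$ has no pole. By Cauchy's estimates, $f_W(1/n)$ differs from the Taylor polynomial of degree $3q-1$ by at most
\[2(CN)^{CN}(CN^2/n)^{3q}\le n^{-q-1},\]
where we used $N\lesssim q$ and $n\ge(Cq)^C$. Expanding $\prod_j(F_n(\alpha_j)-1)$ into $2^m$ terms of the form $\pm W$ completes the proof of Proposition \ref{prop:expansion}. \qed

\end{document}
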